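# A central limit theorem for the Euclidean minimal matching in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the shortest perfect matching of $n$ uniform points in $[0,1]^d$, $d\ge3$, has variance asymptotic to $\sigma_d^2n^{1-2/d}$ with $\sigma_d>0$, and that it is asymptotically normal in total variation. A limit law was previously known only for $d\le 2$. The proof combines the Malliavin–Stein method with matching duality.

## 1. Introduction

For even $n$, let $\mathcal M_n$ be the minimum total Euclidean length of a perfect matching of $n$ independent uniform points in $[0,1]^d$.

**Theorem 1.** For every $d\ge3$ there is $\sigma_d\in(0,\infty)$ such that, as $n\to\infty$ through even integers,
$$\frac{\operatorname{Var}\mathcal M_n}{n^{1-2/d}}\to\sigma_d^2,\qquad d_{TV}\Big(\frac{\mathcal M_n-E\mathcal M_n}{n^{1/2-1/d}},\,N(0,\sigma_d^2)\Big)\to0 .$$

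### Previous results

The law of large numbers for $\mathcal M_n$ is classical; see [Y]. The central limit theorem is listed as an open problem in Chatterjee's ICM survey [C1, §5]. The best earlier results that I know of are these.

- Chatterjee [C2] proved that fluctuations are at least of order $n^{1/2-1/d}$ for a class of sampling densities.
- Variance upper bounds of the sharp order, for all $d\ge2$, were obtained in [V].
- Su [Su] recently proved the central limit theorem for $d=2$, in Wasserstein distance, for matching and for the travelling salesman problem.

Su compares the boundary error of a box of side $R$ with its fluctuations. These have orders $R^{d-1}$ and $R^{d/2}$, so the comparison does not extend beyond the plane. Limit theorems are also known for different matching models: the lattice monomer–dimer model [KR], mean-field assignment [M], and the quadratic transport cost [Q].

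For $d\geq3$, both the limit law and the existence of the limiting variance in Theorem 1 are new. We do not obtain a rate of convergence.

### Method

To upgrade weak convergence to total variation (§7), we follow the scheme that Balan and Yuan [BY] use for a wave equation with time-independent Gaussian noise, where martingale methods are unavailable. They use bounds on the first and second Malliavin derivatives to make $\langle DF,-DL^{-1}F\rangle$ concentrate. The Malliavin–Stein inequality [NP] then gives convergence in total variation.

Here the Gaussian noise is an independent displacement of each point. The first derivative of the matching length is bounded pointwise. The second derivative has no pointwise bound like that in [BY], and only the averaged bound (7) is available. The limit law itself comes from a block approximation, which uses this weaker bound as follows.

1. We superpose the optimal matching and a blockwise optimal matching. They differ along alternating paths. Duality shows that two distinct paths rarely come close (§3).
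2. So in a typical box of side $R$, one matching can be changed into the other at cost $O(R)$, rather than $O(R^{d-1})$. Since $R\ll R^{d/2}$, the second-derivative bound forces the two gradients to agree weakly (§4).
3. A Poincaré inequality, proved by chaos expansion, turns this into a variance estimate (§5). Theorem 1 follows in §§6–7.

Step 1 is inspired by the single-domain-wall theorem of Newman and Stein [NS], by [KR], and by rigidity arguments for point processes [GP]. Step 2 is an Imry–Ma comparison of energy with fluctuation, as in [AW, Su].

## 2. Preliminaries

Constants $C$ depend only on $d\ge3$. Throughout, $n$ is even and large compared with any fixed parameters. Put $\lambda=n^{1/d}$ and $\Lambda=[0,\lambda]^d$, and let $X_1,\dots,X_n$ be independent and uniform in $\Lambda$. Let $F$ be their minimal matching length, so that $F$ has the law of $\lambda\mathcal M_n$.

If $\nu_i$ is the distance from $X_i$ to its nearest neighbour, then $P(\nu_i<r)\le Cr^d$. Hence
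$$E\nu_i^{-1}\le C,\qquad EF\ge\tfrac12\textstyle\sum_iE\nu_i\ge n/C. \tag{1}$$

The *grid of mesh $r$* is the partition of $\Lambda$ into $\lfloor\lambda/r\rfloor^d$ congruent cubes. Their side lies in $[r,2r]$ and tends to $r$ as $n\to\infty$.

Fix $K\ge2$ and call the cubes of the grid of mesh $K$ *blocks*. Let $w(x)$ be the distance from $x$ to the union of the block boundaries. On the vertex set $[n]\cup\{*\}$, define edge lengths
$$|ij|=|X_i-X_j|,\qquad |i*|=w(X_i).$$
Write $|J|$ for the total length of a multiset of edges $J$. We call $J$ a *join* if each $i\in[n]$ has odd degree, and a *wired matching* if each $i\in[n]$ has degree one.

Let $F^K$ be the minimum length of a wired matching. This is the blockwise version of the standard boundary functional [Y], and it is defined for any number of points. Put
$$G=F-F^K\ge0 .$$
A quantity $a(n,K)$ is *negligible* if $\lim_{K\to\infty}\limsup_{n\to\infty}|a(n,K)|/n=0$.

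**Lemma 2.**

(a) Every join has length at least $F^K$. Every join avoiding $*$ has length at least $F$.

(b) $F$ and $F^K$ are symmetric and 1-Lipschitz in each point. They are unchanged when two coincident points are deleted.

(c) $F^K$ is the sum over blocks of the optimal wired cost of the points in each block. Adding one point changes it by at most $K$.

(d) Any even number $m$ of points of $\Lambda$ can be perfectly matched with length at most $C\lambda m^{1-1/d}$. In particular $F\le Cn$.

(e) Almost surely, every subset of the points has a unique optimal wired matching, and every even subset has a unique optimal perfect matching.

*Proof.* (a) Since $n$ is even, $*$ has even degree. So a join contains $n/2$ edge-disjoint paths that pair up $[n]$. A path from $i$ to $j$ has length at least $|ij|$ if it avoids $*$. Otherwise it has length at least $|i*|+|j*|$, because $w$ is 1-Lipschitz.

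(b) Symmetry and the Lipschitz bound are clear. Two coincident points can be matched together at no cost. Conversely, if they have other partners, delete the two points and connect those partners (adding nothing if both are $*$). This does not increase the length.

(c) For points in different blocks, $|ij|\ge|i*|+|j*|$. A new point, or the partner of a deleted point, can be matched to $*$. This increases the length by at most $\max w\le K$.

(d) Repeatedly match a closest pair. Among $k$ points, such a pair is at distance at most $C\lambda k^{-1/d}$.

(e) Two distinct wired matchings give some vertex $i$ different partners. As a function of $X_i=x$, their length difference is, up to sign and a constant, $|x-X_j|-|x-X_k|$ or $|x-X_j|-w(x)$. Since $w$ is piecewise affine, both functions have Lebesgue-null level sets. ∎

Let $M$ be the optimal perfect matching and $M'$ the optimal wired matching. Each $i\in[n]$ meets either no edge of $M\triangle M'$, or one edge from each matching. A cycle of $M\triangle M'$ avoiding $*$ could be switched in both matchings, changing their lengths by opposite amounts. This would contradict (e).

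Thus $M\triangle M'$ is a union of alternating paths from $*$ to $*$, disjoint except at $*$. We call these paths *strands*. There are $U/2$ strands, where $U$ is the number of points that $M'$ matches to $*$.

We have $U\le\#\{i:w(X_i)\le\sqrt K\}+F^K/\sqrt K$. Rematching these $U$ points by (d) gives $G\le C\lambda U^{1-1/d}$. By Jensen's inequality,
$$EU\le CnK^{-1/2},\qquad EG\le CnK^{-1/3}. \tag{2}$$

## 3. Distinct strands rarely meet

Fix $s>0$. A vertex $i\in[n]$ on a strand is a *contact* if some $j\in[n]$ on a different strand satisfies $|ij|\le s$. Let $\mathcal C_s$ be the number of contacts.

**Proposition 3.** For each fixed $s$, $E\mathcal C_s$ is negligible.

*Proof.* For $i,j\in[n]$ on the same strand, let $S(i,j)$ be the length of the $M$-edges between them minus the length of the $M'$-edges between them.

Call a vertex $i$ on a strand *$\ell$-interior* if its strand has at least $\ell$ contacts strictly on each side of $i$. Orient the strand, and let $i_b$ and $i_{-b}$ be the $b$-th contacts after and before $i$. Define
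$$\Theta_\ell(i)=\frac1\ell\sum_{b=1}^{\ell}S(i_{-b},i_b).$$
This does not depend on the orientation. We show that, for most dyadic $\ell$, $\Theta_\ell$ is close to zero at all but a few contacts. We then show that it is rarely close to zero at any vertex.

**Step 1: a potential that is bounded at contacts.** For $B\subset[n]$, let $\operatorname{cut}(B)$ be the set of edges with exactly one end in $B$, including edges to $*$.

The Edmonds–Johnson theorem ([EJ]; see [Sch, Ch. 29]) states that, for nonnegative lengths, the minimum length of a $T$-join equals the maximum value of a fractional packing of $T$-cuts. Apply it with $T=[n]$ and use Lemma 2(a). We obtain numbers $z_B\ge0$, indexed by the odd subsets $B\subset[n]$, such that
$$\sum_Bz_B=F^K,\qquad\sum_{B:\,e\in\operatorname{cut}(B)}z_B\le|e|\quad\text{for every edge }e. \tag{3}$$

Both matchings cross each of these cuts an odd number of times. Summing (3) over $e\in M'$ shows that $M'$ crosses $\operatorname{cut}(B)$ exactly once whenever $z_B>0$. Call $B$ *good* if $z_B>0$ and $M$ also crosses $\operatorname{cut}(B)$ exactly once. Summing (3) over $e\in M$ shows that the remaining sets have total weight at most $G/2$.

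Set
$$r(e)=|e|-\sum_{B\text{ good}:\ e\in\operatorname{cut}(B)}z_B\ \ge0.$$
Then
$$\sum_{e\in M}r(e)+\sum_{e\in M'}r(e)=F+F^K-2\sum_{B\text{ good}}z_B\le2G. \tag{4}$$

A strand that meets $B$ crosses $\operatorname{cut}(B)$ at least twice, since $*\notin B$. So a good set meets at most one strand. That strand enters once and leaves once, through edges of different matchings.

Put $\epsilon_B=1$ if it enters through $M$, and $\epsilon_B=-1$ otherwise. For $i$ on a strand, define
$$\psi(i)=\sum_{B\text{ good}:\ i\in B}\epsilon_Bz_B.$$
If $i$ precedes $j$ on a strand, telescoping gives
$$\big|S(i,j)-(\psi(j)-\psi(i))\big|\le\sum_{e\text{ between }i\text{ and }j}r(e). \tag{5}$$

Suppose that $i$ is a contact, and that $k$ lies on another strand with $|ik|\le s$. Every good set containing $i$ excludes $k$. So (3), applied to the edge $ik$, gives $|\psi(i)|\le s$.

**Step 2: $\Theta_\ell$ is small at contacts.** Let $c_1,\dots,c_p$ be the contacts of one strand, in order. Put $f(a)=\psi(c_a)$ for $1\le a\le p$, and $f=0$ elsewhere on $\mathbb Z$. Let
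$$T_\ell f(a)=\frac1\ell\sum_{b=1}^\ell\big(f(a+b)-f(a-b)\big).$$
For $|\theta|\le\pi$, the Fourier multiplier of $T_\ell$ has modulus
$$\frac2\ell\Big|\sum_{b=1}^\ell\sin b\theta\Big|\le C\min\big(\ell|\theta|,(\ell|\theta|)^{-1}\big).$$
By Plancherel's theorem, $\sum_{k\ge1}\|T_{2^k}f\|_2^2\le C\|f\|_2^2\le Cs^2p$.

For $\ell<a\le p-\ell$, (5) bounds $|\Theta_\ell(c_a)-T_\ell f(a)|$ by the sum of $r(e)$ between $c_{a-\ell}$ and $c_{a+\ell}$. Each edge occurs for at most $2\ell$ values of $a$. By (4), these errors sum to at most $4\ell G$ over all strands. Also, at most $\ell U$ contacts fail to be $\ell$-interior.

Let $\mathcal N_{\ell,\delta}$ be the number of $\ell$-interior vertices with $|\Theta_\ell|\le\delta$. We have shown that
$$\mathcal C_s\le\ell U+\frac{8\ell G}{\delta}+\frac4{\delta^2}\sum_{\text{strands}}\|T_\ell f\|_2^2+\mathcal N_{\ell,\delta}.$$
Averaging over $\ell=2,4,\dots,2^m$ gives
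$$\mathcal C_s\le2^m\Big(U+\frac{8G}\delta\Big)+\frac{Cs^2n}{m\delta^2}+\frac1m\sum_{k=1}^m\mathcal N_{2^k,\delta}. \tag{6}$$

**Step 3: $\Theta_\ell$ is rarely small.** We claim that $E\mathcal N_{\ell,\delta}\le n\,\eta(\delta)$, where $\eta(\delta)\to0$ as $\delta\to0$ and $\eta$ does not depend on $n,K,\ell$. By symmetry it suffices to consider vertex 1.

If vertex 1 is $\ell$-interior, it has distinct partners $j,k\in[n]$ in $M$ and $M'$ respectively. Fix $j,k$ and consider the event that these are its partners.

On this event, $M\setminus\{1j\}$ is the optimal perfect matching of the points other than $1,j$. Likewise, $M'\setminus\{1k\}$ is the optimal wired matching of the points other than $1,k$. So the strands, as labelled paths, are determined by $j,k,X_2,\dots,X_n$.

The same data determine which other vertices on the strand of 1 are contacts. Indeed, this depends only on their distances to vertices of other strands. Hence, on this event,
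$$\Theta_\ell(1)=|X_1-X_j|-|X_1-X_k|+h_{jk}(X_2,\dots,X_n)$$
for some function $h_{jk}$.

Since $F^K\le F\le Cn$, the probability that an edge of $M$ or $M'$ at vertex 1 is longer than $\rho$ is at most $C/\rho$. Put
$$\phi_{\rho,\delta}(y)=\sup_{h\in\mathbb R}\operatorname{Leb}\big\{x:\ |x|\le\rho,\ \big||x|-|x-y|+h\big|\le\delta\big\}.$$
Integrate first over $X_1$ and then over $X_k$, each of density $1/n$. Summing over the fewer than $n^2$ pairs $(j,k)$ gives
$$\frac{E\mathcal N_{\ell,\delta}}n\le\frac C\rho+\int_{|y|\le2\rho}\phi_{\rho,\delta}(y)\,dy .$$

For $y\ne0$, the image of Lebesgue measure on $\{|x|\le\rho\}$ under $x\mapsto|x|-|x-y|$ is finite and has no atoms. Hence $\phi_{\rho,\delta}(y)\to0$ as $\delta\to0$. Dominated convergence, followed by $\rho\to\infty$, proves the claim.

Finally, take expectations in (6) and use (2):
$$\limsup_{K\to\infty}\limsup_{n\to\infty}\frac{E\mathcal C_s}n\le\frac{Cs^2}{m\delta^2}+\eta(\delta).$$
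Let $m\to\infty$ and then $\delta\to0$. ∎

## 4. Comparing the gradients

Let $\mathbb T=(\mathbb R/2\lambda\mathbb Z)^d$. Let $\Phi:\mathbb T\to\Lambda$ replace each coordinate by its distance to $2\lambda\mathbb Z$. This map is 1-Lipschitz and sends the uniform law to the uniform law. Through $\Phi$, we identify functions on $\Lambda^n$ with functions on $\mathbb T^n$ that are even in each scalar coordinate.

Let $\xi$ be a standard Gaussian vector in $(\mathbb R^d)^n$. For Lipschitz $H$, put
$$P_tH(y)=EH(y+\sqrt t\,\xi),\qquad\mathcal E(H)=E|\nabla H|^2,$$
where the second expectation is under the uniform law. By Lemma 2(b), $|\nabla_iF|\le1$ and $|\nabla_iF^K|\le1$. By Lemma 2(e), almost surely $\nabla F=\nabla|M|$ and $\nabla F^K=\nabla|M'|$, with the edge sets held fixed.

**Proposition 4.** Fix $t\in(0,1]$. Let $Y$ be uniform on $\mathbb T^n$, and let $V\in(\mathbb R^d)^n$ be random with all $|V_i|\le1$. Suppose that $(Y,V)$ is independent of $\xi$, and put $Z=Y+\sqrt t\,\xi$. Then $E|\langle V,\nabla G(Z)\rangle|$ is negligible, uniformly over such $V$.

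*Proof.* The points $X_i=\Phi(Z_i)$ are independent and uniform, so §§2–3 apply to them. Fix $R\ge2$ and $\varepsilon\in(0,1]$. For each cube $q$ of the grid of mesh $R$, put
$$I_q=\{i:\Phi(Y_i)\in q\},\qquad N_q=|I_q|,\qquad V^q_i=V_i1_{\{i\in I_q\}},$$
$$\Delta_q=F(Z+\varepsilon V^q)+F(Z-\varepsilon V^q)-2F(Z).$$
There are at most $n/R^d$ cubes, and $EN_q^2\le CR^{2d}$.

**Step 1: the second derivative.** Condition on $(Y,V)$ and let $g(u)=E_\xi F(Z+uV^q)$. Gaussian integration by parts gives
$$g''(u)=t^{-1/2}E_\xi\big[\langle V^q,\nabla F(Z+uV^q)\rangle\,\langle V^q,\xi\rangle\big].$$
The first factor in the expectation is at most $N_q$ in absolute value. The second has variance at most $N_q$. Therefore
$$|E_\xi\Delta_q|\le\varepsilon^2t^{-1/2}N_q^{3/2}. \tag{7}$$

**Step 2: switching one strand.** Call $q$ *regular* if

1. $\operatorname{dist}(q,\partial\Lambda)>2R$;
2. $|\xi_i|\le R$ for all $i\in I_q$;
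3. $I_q$ meets at most one strand.

Under condition 2, the points $X_i$ with $i\in I_q$ are within distance $s=(2\sqrt d+2)R$ of each other. Put $\Xi_q=\sum_{i\in I_q}\nu_i^{-1}$. We claim that for regular $q$,
$$\varepsilon|\langle V^q,\nabla G\rangle|\le-\Delta_q+CR+8\varepsilon^2\Xi_q. \tag{8}$$
Here and below, functions without an argument are evaluated at $Z$.

For $i\in I_q$, the map $\Phi$ is an isometry on the ball of radius $2R$ about $Y_i$, and this ball contains $Z_i\pm\varepsilon V_i$. We use the inequality
$$|x+h|\le|x|+\frac{\langle x,h\rangle}{|x|}+\frac{|h|^2}{2|x|}.$$
It shows that every edge set $J$ avoiding $*$, with all degrees at most two, satisfies
$$|J|(Z\pm\varepsilon V^q)\le|J|\pm\varepsilon\langle V^q,\nabla|J|\rangle+4\varepsilon^2\Xi_q. \tag{9}$$
Taking $J=M$ gives
$$F(Z\mp\varepsilon V^q)\le F\mp\varepsilon\langle V^q,\nabla F\rangle+4\varepsilon^2\Xi_q. \tag{10}$$

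Note that $\nabla_iG=0$ unless $i$ is on a strand. If at most one vertex of $I_q$ is on a strand, then $|\langle V^q,\nabla G\rangle|\le2$, and (8) follows from (10).

Otherwise, let $a$ and $b$ be the first and last vertices of $I_q$ on its unique strand. Let $\gamma$ be the part of the strand between them. It may leave $q$ and return many times. Put $J=M\triangle\gamma$.

Adding the edge $ab$ to $M'\triangle\gamma$ gives a join of length $F^K+S(a,b)+|ab|$. By Lemma 2(a), $S(a,b)\ge-s$. Hence
$$|J|=F-S(a,b)\le F+s.$$

At every vertex of $I_q\setminus\{a,b\}$, the unique edge of $J$ is the edge of $M'$. At $a$ and $b$, the degree of $J$ is zero or two. Thus $|\langle V^q,\nabla|J|-\nabla F^K\rangle|\le6$.

Adding $ab$ to $J$ gives a join avoiding $*$. After the displacement, $ab$ has length at most $s+2$. Lemma 2(a) and (9) now give
$$F(Z\pm\varepsilon V^q)\le F+2s+8\pm\varepsilon\langle V^q,\nabla F^K\rangle+4\varepsilon^2\Xi_q .$$
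Adding (10), for each choice of sign, proves (8).

**Step 3: summation.** For any cube, $|\langle V^q,\nabla G\rangle|\le2N_q$ and $\Delta_q\le2\varepsilon N_q$. So (8) holds for irregular cubes once $4\varepsilon N_q$ is added to its right side.

Let $\mathcal I$ be the number of irregular cubes. Sum over $q$, take expectations, and use (1), (7) and the Cauchy–Schwarz inequality:
$$\frac{E|\langle V,\nabla G\rangle|}n\le C\Big(\frac{\varepsilon R^{d/2}}{\sqrt t}+\frac{R^{1-d}}\varepsilon+\varepsilon\Big)+C\Big(\frac{R^dE\mathcal I}n\Big)^{1/2}.$$
If $q$ satisfies condition 2 but not condition 3, then $I_q$ contains a contact. Hence
$$E\mathcal I\le C(\lambda/R)^{d-1}+nP(|\xi_1|>R)+E\mathcal C_s.$$

Choose $\varepsilon=R^{1/2-3d/4}$. By Proposition 3,
$$\limsup_{K\to\infty}\limsup_{n\to\infty}\sup_V\frac{E|\langle V,\nabla G\rangle|}n\le\frac{CR^{1/2-d/4}}{\sqrt t}+C\big(R^dP(|\xi_1|>R)\big)^{1/2}.$$
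Since $d\ge3$, the right side tends to zero as $R\to\infty$. ∎

We have $\mathcal E(P_tG)=E\langle\nabla P_tG(Y),\nabla G(Z)\rangle$. Taking $V=\frac12\nabla P_tG(Y)$ shows that
$$\mathcal E(P_tG)\ \text{ is negligible for each fixed }t\in(0,1]. \tag{11}$$

## 5. From gradients to variance

The usual Poincaré inequality on $\Lambda^n$ loses a factor $\lambda^2$. We avoid this loss by using the fact that a close pair of points can be moved anywhere at small cost.

Let $q(x)$ be the cube containing $x$ in the grid of mesh 1. For $H:\Lambda^n\to\mathbb R$, define
$$H^\flat(x_1,x_3,\dots,x_n)=\frac1{|q(x_1)|}\int_{q(x_1)}H(x_1,y,x_3,\dots,x_n)\,dy.$$
Write $\operatorname{Var}_1$ for the variance in the first variable.

**Lemma 5.** For symmetric Lipschitz $H$,
$$\operatorname{Var}H\le4n\,E\operatorname{Var}_1(H^\flat)+C\mathcal E(H).$$

*Proof.* Let $H=\sum_{A\subset[n]}H_A$ be the Hoeffding decomposition. Thus $H_A$ depends only on the variables in $A$ and has mean zero in each of them. For $|A|=p$ and $i\in A$, put $h_p=EH_A^2$ and $g_p=E|\nabla_iH_A|^2$. By orthogonality,
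$$\operatorname{Var}H=\sum_{p\ge1}\binom nph_p,\qquad\mathcal E(H)=\sum_{p\ge1}e_p,\quad\text{where } e_p=p\binom npg_p .$$

For $p>n/2$, the Poincaré inequality on $\Lambda$ gives $h_p\le\lambda^2g_p\le2pg_p$. So $\binom nph_p\le2e_p$.

Now let $1\le p\le n/2$, and take $A\subset\{3,\dots,n\}$ with $|A|=p-1$. Let $\Pi$ average the first variable over its grid cube, and let $E_1$ integrate out that variable. By the symmetry of $H$,
$$(H^\flat)_{A\cup\{1\}}=(I+\Pi)H_{A\cup\{1\}}+(I-E_1)\big(H_{A\cup\{1,2\}}\big)^\flat. \tag{12}$$
Since $\Pi$ is an orthogonal projection, the first term on the right has squared norm at least $h_p$.

For $\varphi$ of mean zero on $\Lambda$, the Sobolev–Poincaré inequality states that
$$\|\varphi\|_{L^{2d/(d-2)}(\Lambda)}\le C\|\nabla\varphi\|_{L^2(\Lambda)}$$
with respect to Lebesgue measure. By scaling, $C$ does not depend on $\lambda$. So the squared average of $\varphi$ over a grid cube is at most $C\int_\Lambda|\nabla\varphi|^2$.

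Apply this to $H_{A\cup\{1,2\}}$ in its second variable. Since $|\Lambda|=n$, the last term in (12) has squared norm at most $Cng_{p+1}$. Therefore
$$h_p\le2E\big[(H^\flat)_{A\cup\{1\}}^2\big]+Cng_{p+1}.$$

Multiply by $\binom np$, and use
$$\binom np\le2n\binom{n-2}{p-1},\qquad e_{p+1}=(n-p)\binom npg_{p+1}.$$
This gives
$$\binom nph_p\le4n\sum_{A\subset\{3,\dots,n\},\ |A|=p-1}E\big[(H^\flat)_{A\cup\{1\}}^2\big]+Ce_{p+1}.$$
Summing over $p$ proves the lemma. ∎

**Proposition 6.** Let $H$ be symmetric and 2-Lipschitz in each point. Suppose that $H(x,x,x_3,\dots,x_n)$ does not depend on $x$. Then for $t\in(0,1]$,
$$\frac{\operatorname{Var}H}n\le Ct+C\Big(\frac{\mathcal E(P_tH)}n\Big)^{1/(d+2)}.$$

*Proof.* Put $H_t=P_tH$ and $\theta=\mathcal E(H_t)/n\le4$. The function $H_t$ is symmetric and 2-Lipschitz in each point. By Fourier expansion, $E(H-H_t)^2\le t\mathcal E(H)\le4tn$. By Lemma 5, it therefore suffices to prove
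$$E\operatorname{Var}_1(H_t^\flat)\le Ct+C\theta^{1/(d+2)}. \tag{13}$$

In the definition of $H_t(x,x,x_3,\dots,x_n)$, replace $\xi_2$ by $\xi_1$. This changes the value by at most $C\sqrt t$, and the result does not depend on $x$. It remains to compare $H_t^\flat$ with $H_t(x_1,x_1,x_3,\dots,x_n)$.

Let $\varphi$ be 2-Lipschitz on a grid cube $q$, with average $\bar\varphi$, and put $u=\max_q|\varphi-\bar\varphi|\le C$. Then $|\varphi-\bar\varphi|\ge u/2$ on a set of volume at least $u^d/C$. Hence
$$u^{d+2}\le C\int_q|\varphi-\bar\varphi|^2\le C\int_q|\nabla\varphi|^2.$$
By Jensen's inequality,
$$E\big|H_t^\flat-H_t(X_1,X_1,X_3,\dots,X_n)\big|^2\le C\Big(nE\big[|\nabla_2H_t|^2\,1_{\{q(X_1)=q(X_2)\}}\big]\Big)^{2/(d+2)}.$$

Let $N'$ be the number of other points in the cube of $X_2$. By symmetry, the quantity in parentheses equals $\frac n{n-1}E[|\nabla_2H_t|^2N']$. We have $|\nabla_2H_t|\le2$, $E|\nabla_2H_t|^2=\theta$ and $E(N')^2\le C$. So this quantity is at most $C\sqrt\theta$, which proves (13). ∎

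By Lemma 2(b), Proposition 6 applies to $F$ and to $G$. For $G$, use (11) and then let $t\to0$. We obtain
$$\operatorname{Var}F\le Cn,\qquad\operatorname{Var}G\ \text{ is negligible.} \tag{14}$$

## 6. The limiting variance and weak convergence

**Lemma 7.** For fixed $K$ there is $\sigma_K\ge0$ such that $\operatorname{Var}F^K/n\to\sigma_K^2$ and $(F^K-EF^K)/\sqrt n\Rightarrow N(0,\sigma_K^2)$.

*Proof.* We use the standard de-Poissonization argument, as in [PY]. Extend the sample to an infinite independent sequence in $\Lambda$. Let $F_j^K$ be the wired cost of the first $j$ points. Put $\kappa_j=F^K_{j+1}-F_j^K$, so that $|\kappa_j|\le K$. Let $K_n\to K$ be the side of a block.

Condition on which block contains each point. Then $\kappa_j$ has mean $K_na(k_j)$. Here $k_j$ counts the earlier points in the block of $X_{j+1}$, and $a$ is a bounded function that does not depend on $n$.

For $j\ne j'$, the points $X_{j+1}$ and $X_{j'+1}$ lie in different blocks with probability tending to one. In that case $\kappa_j$ and $\kappa_{j'}$ are conditionally independent. Moreover, $(k_j,k_{j'})$ converges in law to a pair of independent Poisson$(K^d)$ variables, uniformly over distinct $j,j'$ within $n^{2/3}$ of $n$.

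Put $\mu=K\,Ea(\mathrm{Poisson}(K^d))$. Then $E[(\kappa_j-\mu)(\kappa_{j'}-\mu)]\to0$ uniformly in that range. Let $N$ be an independent Poisson$(n)$ variable. Expanding the square gives
$$E\big|F_N^K-F_n^K-\mu(N-n)\big|^2\le o(1)E(N-n)^2+C_KE|N-n|+C_KE\big[(N-n)^2;\,|N-n|>n^{2/3}\big],$$
which is $o(n)$.

By Lemma 2(c), $F_N^K-\mu N$ is a sum of $n/K_n^d$ independent, identically distributed block terms. Each is bounded by $C_K$ times the number of points in its block. By scaling, the moments of a block term converge as $K_n\to K$. Lyapunov's theorem completes the proof. ∎

The standard deviations of $F$ and $F^K$ differ by at most $\sqrt{\operatorname{Var}G}$. So (14) and Lemma 7 show that $\operatorname{Var}F/n$ converges to a finite limit $\sigma^2$, that $\sigma_K\to\sigma$, and that
$$\zeta_n:=\frac{F-EF}{\sqrt n}\Rightarrow N(0,\sigma^2). \tag{15}$$

**Lemma 8.** $\sigma>0$.

*Proof.* Put $m_n=E\mathcal M_n$. By (1), $m_n\ge n^{1-1/d}/C$. Hence there is $c>0$ such that $n^{1/d}(m_n-m_{n-2})\ge c$ for infinitely many even $n$. Otherwise, summation would give $m_n=o(n^{1-1/d})$.

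Take the grid of mesh $r=c/(4\sqrt d)$. Let $T$ count the pairs of points that share a cube, and let $\alpha\ge r^d/n$ be the probability that a given pair does so. The corresponding indicators are pairwise independent, so $\operatorname{Var}T\le\binom n2\alpha$.

If $X_1$ and $X_2$ share a cube, then $F\le F(X_3,\dots,X_n)+c/2$. For the values of $n$ above, this gives
$$\operatorname{Cov}(F,T)\le\binom n2\alpha\Big(\frac c2-\lambda(m_n-m_{n-2})\Big)\le-\binom n2\frac{\alpha c}2 .$$
By the Cauchy–Schwarz inequality, $\operatorname{Var}F\ge(n-1)r^dc^2/8$ for infinitely many $n$. Since $\operatorname{Var}F/n$ converges, its limit is positive. ∎

## 7. Convergence in total variation

We use the Malliavin–Stein inequality ([NP]; see [N, Theorem 5.2]). Let $f$ be a Lipschitz function of a standard Gaussian vector $\xi$, and let $v>0$. Then
$$d_{TV}\big(f-Ef,\,N(0,v)\big)\le\frac2vE|\Gamma-v|, \tag{16}$$
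where, by Mehler's formula,
$$\Gamma=\langle Df,-DL^{-1}f\rangle=\int_0^1E'\big\langle\nabla f(\xi),\nabla f(a\xi+\sqrt{1-a^2}\,\xi')\big\rangle\,da.$$
Here $E'$ integrates over an independent copy $\xi'$ of $\xi$. We also use $E\Gamma=\operatorname{Var}f\ge|E\nabla f|^2$, where the inequality comes from projecting onto the first chaos.

Apply Proposition 6 to $F$ and use $\sigma>0$. This gives $t\in(0,1]$ and $c>0$ such that $\mathcal E(P_tF)\ge cn$ for all large $n$. Fix this $t$.

Let $Y$ be uniform on $\mathbb T^n$ and independent of $\xi,\xi'$. Conditionally on $Y$, take $f(\xi)=F(Y+\sqrt t\,\xi)$. Put
$$Z=Y+\sqrt t\,\xi,\qquad Z^a=Y+\sqrt t\,\big(a\xi+\sqrt{1-a^2}\,\xi'\big),\qquad O_a=\langle\nabla F(Z),\nabla F(Z^a)\rangle.$$
Then $\Gamma=t\int_0^1E'O_a\,da$. Averaging over $Y$ as well,
$$v_n:=E\Gamma/n\ge t\,\mathcal E(P_tF)/n\ge ct.$$

We claim that
$$E|\Gamma-E\Gamma|=o(n). \tag{17}$$
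Since $|O_a|\le n$, it suffices to prove that $E|O_a-EO_a|=o(n)$ for each fixed $a\in(0,1)$.

Define $O_a^K$ in the same way as $O_a$, with $F^K$ in place of $F$. Then
$$O_a-O_a^K=\langle\nabla F(Z),\nabla G(Z^a)\rangle+\langle\nabla G(Z),\nabla F^K(Z^a)\rangle .$$
Proposition 4 applies to the first term, with base point $Y+a\sqrt t\,\xi$, noise $\xi'$, time $t(1-a^2)$ and $V=\nabla F(Z)$. It also applies to the second term, because $(Z,Z^a)$ is exchangeable. So $E|O_a-O_a^K|$ is negligible.

The pairs $(Z_i,Z_i^a)$ are independent. By Lemma 2(c), resampling one pair changes the gradients in $O_a^K$ only at the points of at most four blocks. The Efron–Stein inequality therefore gives $\operatorname{Var}O_a^K\le C_Kn$. Thus
$$E|O_a-EO_a|\le2E|O_a-O_a^K|+\sqrt{C_Kn}.$$
Divide by $n$, let $n\to\infty$, and then let $K\to\infty$. This proves (17).

Let $W$ be an independent standard normal variable, and put
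$$\zeta_n'=E[\zeta_n\mid Y]+\sqrt{v_n}\,W.$$
Apply (16) conditionally on $Y$, with $v=nv_n$, and average over $Y$. By (17), $d_{TV}(\zeta_n,\zeta_n')\to0$. By (15), it follows that $\zeta_n'\Rightarrow N(0,\sigma^2)$.

The characteristic function of $\zeta_n'$ at $u$ is bounded by $e^{-ctu^2/2}$. By Fourier inversion and dominated convergence, the densities of $\zeta_n'$ converge pointwise to the $N(0,\sigma^2)$ density. Scheffé's lemma gives convergence in total variation for $\zeta_n'$, and hence for $\zeta_n$.

Since $F$ has the law of $n^{1/d}\mathcal M_n$, Theorem 1 follows with $\sigma_d=\sigma$. ∎

**Remark.** For odd $n$, leave one optimally chosen point unmatched. The resulting cost differs from $\mathcal M_{n-1}$ by at most $\sqrt d=o(n^{1/2-1/d})$. So the variance asymptotics and convergence in distribution hold along all integers.
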